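\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\Se{\mathbb{S}}
\def\k{\mathbf{k}}
\def\D{\mathcal{D}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\h{\mathcal{H}}
\def\q{\mathsf{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
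\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Sdim}{Sdim}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\BC}{Bar}

\title[Orlov's conjecture in positive characteristic]{Orlov's conjecture in positive characteristic and short resolutions of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Orlov's conjecture in positive characteristic: the derived category of a smooth variety $X$ over any field of characteristic $p>0$ has Rouquier dimension $\dim X$.

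We also show that its diagonal dimension is at most $\dim X+1$ when the ground field is perfect of characteristic $p$, or algebraic over $\QQ$. The classical bound is $2\dim X$, and over $\CC$ it cannot be improved.

Both results come from a theorem on smooth dg algebras. It shows that Qiu's global dimension, defined by stability conditions, bounds the number of cones needed to generate a smooth and proper category. The main tool is a four-term complex of Nil $K$-theory spectra that recovers Hochschild homology in characteristic $p$.

\vskip .3cm
{\parindent=0pt \it Key words:} global dimension, Rouquier dimension, diagonal dimension, Serre dimension, Nil $K$-theory
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Global dimension and generation}
Following his work with Ikeda \cite{IQ}, Qiu \cite{Q} proposed
\[
  \gldim\D=\inf_{\sigma=(Z,\mathcal P)}\ \sup\{\phi_2-\phi_1\mid \Hom(\mathcal P(\phi_1),\mathcal P(\phi_2))\ne0\}
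\]
as the global dimension of a triangulated category $\D$, where $\sigma$ runs over stability conditions. For a Dynkin quiver with Coxeter number $h$ he obtained the value $1-2/h$, attained at the Gepner point.

The global dimension of a finite dimensional algebra over a perfect field controls two things:
\begin{enumerate}
\item the number of cones needed to build any complex from projective modules;
\item the length of a projective resolution of the diagonal bimodule.
\end{enumerate}
The categorical versions of these numbers are the Rouquier dimension $\Rdim$ \cite{Ro} and the diagonal dimension $\Ddim$ \cite{BF,EL}, and $\Rdim\le\Ddim$. It is natural to ask whether $\gldim\D$ controls them too. Kikuta--Ouchi--Takahashi \cite{KOT} showed that $\gldim\D$ is at least the upper Serre dimension $\Sdim\D$. Elagin--Lunts \cite{EL} conjectured that $\Rdim\le\Sdim$ for smooth and proper categories whose upper and lower Serre dimensions agree.

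\subsection{Orlov's conjecture and the diagonal}
For a smooth quasi-projective variety $X$ of dimension $n$, write $\Rdim X$ and $\Ddim X$ for the dimensions of $\D^b(\coh X)$. Rouquier's arguments \cite{Ro} give
\[ n\le\Rdim X\le\Ddim X\le 2n. \]
Orlov \cite{Or} conjectured that $\Rdim X=n$ and proved this for curves. Other known cases include affine varieties, quadrics and flag varieties of type A \cite{Ro}, del Pezzo surfaces \cite{BF}, some blow-ups \cite{Pi}, quasi-affine varieties \cite{Ol1}, toric varieties \cite{FH,HHL} and some varieties with a Weinstein mirror \cite{BC}. Olander \cite{Ol1} proved the analogue in which the generator is replaced by a countable family. He also showed that $\Ddim X=2$ for projective curves of positive genus \cite{Ol2}. See \cite{LP} for recent extensions of the bound $2n$.

\begin{theorem}\label{thm:Orlov}
Let $X$ be a smooth separated scheme of finite type and pure dimension $n$ over a field of characteristic $p>0$. Then $\Rdim X=n$.
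\end{theorem}

There is no condition on $p$, and $X$ need not be proper or liftable. For the diagonal, we consider fields satisfying
\begin{equation}\label{eq:field}
  \text{$\k$ is perfect of characteristic $p>0$, or $\k$ is algebraic over $\QQ$.}
\end{equation}

\begin{theorem}\label{thm:diag}
Let $X$ be a smooth separated scheme of finite type and pure dimension $n$ over a field satisfying \eqref{eq:field}. Then $\Ddim X\le n+1$.
\end{theorem}

The condition on the field matters. For a complex elliptic curve $C$ with transcendental $j$-invariant, we have $\Ddim C^n=2n$ (Proposition~\ref{pp:trans}).

Both theorems follow from the next one. The terminology is explained in Section~\ref{sec:dim}; all smooth and proper dg algebras are admissible.

\begin{theorem}\label{thm:main}
Let $\k$ satisfy \eqref{eq:field} and let $A$ be an admissible dg algebra over $\k$. Let $r>\Sdim A$ be an integer, with $r\ge3$ in characteristic $p$ and $r\ge1$ in characteristic zero. Then
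\[ \Rdim\per A\le r-1\qquad\text{and}\qquad\Ddim\per A\le r. \]
\end{theorem}

In particular, a smooth and proper category over a perfect field of characteristic $p$ satisfies
\[\boxed{\Rdim\D\le\max\{2,\lfloor\gldim\D\rfloor\},\qquad \Ddim\D\le\max\{3,\lfloor\gldim\D\rfloor+1\}.}\]
We also obtain the inequality $\Sdim\ge0$, conjectured in \cite{EL}, in characteristic $p$. We do not prove $\Rdim\le\Sdim$ in characteristic $p$ when $\Sdim<2$.

\subsection{The method}
The identity of the diagonal bimodule is a class $u$ in Hochschild homology with coefficients in $\Theta=\Se^{-1}[r]$, where $\Se$ is the Serre functor. We lift $u$ to the $K$-theory of $\Theta$-twisted nilpotent endomorphisms, using that the powers of $\Theta$ become highly connected. This $K$-theory satisfies d\'evissage, which Hochschild homology does not. D\'evissage then forces $u$ to have a short representative of a special kind, and both bounds follow.

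In characteristic $p$ there are two obstructions to the lift. The trace from $K$-theory factors through topological Hochschild homology, to which $u$ need not lift, and its image is constrained by the cyclotomic Frobenius. We remove both at once by replacing Nil $K$-theory with a complex
\[ \Nil(\Theta)\xrightarrow{\ F\ }\Nil(\Theta^p)\xrightarrow{1-\rho}\Nil(\Theta^p)\xrightarrow{\ V\ }\Nil(\Theta). \]
Its length is the source of the condition $r\ge3$. It is modelled on the periodic resolution for the cyclic group $C_p$, and on the way Hodge cohomology is recovered from de Rham--Witt cohomology \cite{IR}; compare \cite{AN}. The $K$-theoretic inputs are due to Dundas--Goodwillie--McCarthy \cite{DGM}, Lindenstrauss--McCarthy \cite{LM}, Land--Tamme \cite{LT1,LT2} and Burklund--Levy \cite{BL}.

\subsection{Contents}
Section~\ref{sec:pre} fixes notation and lists the results that we quote. Section~\ref{sec:pos} computes Nil $K$-theory for positive bimodules, and Section~\ref{sec:four} constructs the four-term complex. In Section~\ref{sec:lift} we apply d\'evissage to the class $u$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and its consequences in Section~\ref{sec:app}. Section~\ref{sec:further} poses two questions.

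\section{Preliminaries}\label{sec:pre}
Until Section~\ref{sec:app}, the field $\k$ satisfies \eqref{eq:field}. Dg categories are small and $\k$-linear, and we also regard them as $\k$-linear $\infty$-categories. Tensor products, pushouts and colimits are derived. Modules are right modules, and a bimodule $M(P,Q)$ is contravariant in $P$ and covariant in $Q$. We put $H_j=H^{-j}$. A complex is \emph{$c$-connective} if $H_j=0$ for $j<c$, and \emph{bounded below} if this holds for some $c$. Hochschild homology $\HH$ is taken over $\k$.

\subsection{Three dimensions}\label{sec:dim}
Let $\<G\>_l$ consist of the summands of $l$-step extensions of finite sums of shifts of $G$. Let $A$ be a dg algebra, $\D=\per A$ and $A^e=A^{\mathrm{op}}\otimes A$, and write $\Delta$ for the diagonal bimodule. Then $\Rdim\D$ is the least $l$ with $\D=\<G\>_{l+1}$ for some $G\in\D$. Similarly, $\Ddim\D$ is the least $l$ with $\Delta\in\<G^\vee\boxtimes G\>_{l+1}$ for some $G\in\D$. We use the following fact \cite[Prop.~2.2.4]{BV}.
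\begin{equation}\label{eq:BV}
\parbox{.85\textwidth}{A perfect module that is a summand of an $l$-step extension of arbitrary sums of shifts of a perfect module $G$ lies in $\<G\>_l$.}
\end{equation}

\begin{definition}
A dg algebra $A$ is \emph{admissible} if it is smooth and bounded below, and the bimodule $A^!=\RHom_{A^e}(A,A^e)$ is invertible. We then put
\[ \Sdim A=\limsup_{w\to\infty}\frac1w\sup\{i\mid H^i((A^!)^{\otimes_Aw})\ne0\}. \]
An $A$-bimodule $M$ is \emph{positive} if $M^{\otimes_Aw}$ is $c_w$-connective for all $w\ge1$, for some integers $c_w\to\infty$.
\end{definition}

If $A$ is admissible and $r>\Sdim A$, then $A^![r]$ is positive. If $A$ is smooth and proper, then $A^!$ represents $\Se^{-1}$ \cite{Sh}. By Serre duality, $\Sdim A$ is then the upper Serre dimension of \cite{EL}.

For smooth $A$ we have $A^!\otimes_{A^e}N\simeq\RHom_{A^e}(\Delta,N)$. Let $u\in\HH_0(A;A^!)$ correspond to $\id_\Delta$. By biduality, every bimodule $N$ satisfies
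\begin{equation}\label{eq:u}
  \Hom_{A^e}(A^!,N)\xrightarrow{\ \sim\ }\HH_0(A;N),\qquad \theta\mapsto\theta_*u.
\end{equation}

\subsection{Pairs and their invariants}
A \emph{pair} $(\C;M)$ is a dg category with a bimodule. A morphism of pairs is a functor together with a compatible map of bimodules. An autoequivalence $\Theta$ stands for the bimodule $\RHom(P,\Theta Q)$. Let $\C\ltimes M[-1]$ be the trivial square-zero extension, with $M[-1]$ in weight one. Write $K$ for nonconnective $K$-theory and $\TT$ for the circle group. We define
\[ \Nil(\C;M),\qquad \TC(\C;M),\qquad U(\C;M)=\bigoplus_{w\ge1}U_w(\C;M) \]
as the fibres of $F(\C\ltimes M[-1])\to F(\C)$ for $F=K$, $\TC$ and $\THH$ respectively. Here $w$ is the weight. The symbols $\THH(\C;M)$ and $\HH(\C;M)$ have their usual meaning. All these constructions are Morita invariant.

We use the following results.
\begin{enumerate}
\item[(F1)] The functor $E=\fib(K\to\TC)$ is a localizing invariant, and $E(C)\simeq E(H_0C)$ for every $0$-connective algebra $C$ (\cite[Thm.~7.0.0.2]{DGM}, \cite[\S3]{LT1}).
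\item[(F2)] Let $X$ be a cyclotomic spectrum whose underlying spectrum is a $\k$-module. In characteristic zero $\TC(X)=X^{h\TT}$. In characteristic $p$, $\TC(X)$ is the fibre of a natural map $X^{h\TT}\to(X^{tC_p})^{h\TT}$ \cite{NS}, and it is $(c-1)$-connective if $X$ is $c$-connective \cite[\S2]{CMM}.
\item[(F3)] There are natural $\TT$-equivalences $U_w(\C;M)\simeq\Ind_{C_w}^{\TT}\THH(\C;M^{\otimes w})[-1]$ (\cite{LM}, \cite[\S4]{Ra}). In particular $U_1(\C;M)^{h\TT}\simeq\THH(\C;M)$.
\item[(F4)] In characteristic zero, \eqref{eq:field} gives $\THH(\C;M)=\HH(\C;M)$. In characteristic $p$ we have $\pi_*\THH(\k)=\k[\mu]$ with $|\mu|=2$, and the Frobenius $\varphi_\k\colon\THH(\k)\to\THH(\k)^{tC_p}$ inverts $\mu$ (\cite{NS}, \cite[\S6]{BMS}). Moreover $\THH(\C;M)/\mu=\HH(\C;M)$, and $\THH$ takes tensor products of pairs over $\k$ to tensor products over $\THH(\k)$.
\item[(F5)] Let $\C\to\C'$ be an exact functor of idempotent complete stable $\infty$-categories whose image generates $\C'$. Suppose that $\C$ has a bounded t-structure and that the functor is fully faithful on the heart. Then $K_j(\C)\cong K_j(\C')$ for $j\ge0$, and $K_{-1}(\C)=K_{-1}(\C')=0$ \cite[Thm.~1.3]{BL}. This rests on Quillen's d\'evissage and Barwick's theorem of the heart.
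\end{enumerate}
By (F3) there is a natural \emph{trace}
\[ t\colon\Nil(\C;M)\to\TC(\C;M)\to U(\C;M)^{h\TT}\to U_1(\C;M)^{h\TT}\simeq\THH(\C;M). \]

\section{Nil \texorpdfstring{$K$}{K}-theory of positive bimodules}\label{sec:pos}
In this section $A$ is smooth and bounded below, and $M$ is a positive $A$-bimodule. Neither is assumed to be connective. Our aim is to show that $\Nil(A;M)\simeq\TC(A;M)$.

\subsection{Attaching cells}
Let $R\to B$ be a map of dg algebras and $f\colon N\to B$ a map of $R$-bimodules. Write $R\<N\>$ for the tensor algebra and put
\[ B/f=B\sqcup_{R\<N\>}R, \]
where $N$ maps to zero in $R$. Word length gives an exhaustive filtration of $B/f$ with factors
\begin{equation}\label{eq:words}
  B\otimes_R(N[1]\otimes_RB)^{\otimes_Rj},\qquad j\ge0.
\end{equation}
The next lemma is a case of \cite[Thm.~A]{LT2}. We recall the proof in order to keep track of weights.

\begin{lemma}\label{lem:cell}
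There is an augmented $R$-algebra $C$, with underlying bimodule $R\oplus(N\otimes_RB)$, such that
\[ \Cone\big(E(B)\to E(B/f)\big)\simeq\Cone\big(E(C)\to E(R)\big). \]
If the data are graded by weights, then so is $C$.
\end{lemma}
\begin{proof}
Let $W=\Cone(N\otimes_RB\to B)$. Let $\Gamma$ be the triangular algebra whose modules are triples $(Y,X,Y\otimes_RW\to X)$, with $Y$ an $R$-module and $X$ a $B$-module. The perfect modules $P_R=(R,W)$ and $P_B=(0,B)$ corepresent $Y$ and $X$. The element $1\in W$ gives a map $P_B\to P_R$; let $Z$ be its cone.

A triple is right orthogonal to $Z$ exactly when $Y\to X$ is an equivalence. Such a triple is a $B$-module $X$ with a null-homotopy of $X\otimes_RN\to X$, that is, a $B/f$-module. Hence $\per\Gamma/\<Z\>=\per(B/f)$ up to summands. Also $\per\Gamma/\<P_B\>=\per R$. Put
\[ C=\RHom(Z,Z)=\fib(R\to W/B)=R\oplus(N\otimes_RB). \]
Both cones in the statement are equivalent to the cone of $E(B)\oplus E(C)\to E(\Gamma)$. All the constructions respect weights.
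\end{proof}

\begin{lemma}\label{lem:b}
There is $b\ge0$ such that $A$ is $(-b)$-connective and the following hold for every $c$-connective bimodule $N$.
\begin{enumerate}
\item $N$ has a finite filtration with factors $A\otimes V\otimes A$, where each $V$ is a $(c-b)$-connective complex.
\item $\THH(A;N)$ is $(c-2b)$-connective.
\item If $c\ge2b+2$ and $B$ is a $(-b)$-connective $A$-algebra, then $E(B)\simeq E(B/f)$ for every bimodule map $f\colon N\to B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The diagonal is a retract of a finite extension $\Pi$ of shifts of $A\otimes A$. So $N$ is a retract of $N'=\Pi\otimes_AN\otimes_A\Pi$, which has a filtration as in (1) with $b$ depending only on $\Pi$. As the telescope of an idempotent, $N$ is the cone of an endomorphism of $\bigoplus_{\mathbb N}N'$. This proves (1), after enlarging $b$ so that $A$ is $(-b)$-connective. Part (2) follows from $\THH(A;A\otimes V\otimes A)\simeq\THH(\k;V\otimes A)$.

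For (3), attach the factors of $N$ one at a time. Attaching $A\otimes V\otimes A$ over $R=A$ is the same as attaching $V$ over $R=\k$. The complex $V\otimes B$ is $2$-connective. So $E(\k\oplus V\otimes B)\simeq E(\k)$ by (F1), and Lemma~\ref{lem:cell} shows that $E$ does not change. By \eqref{eq:words} the new algebra is again $(-b)$-connective, so the process continues.
\end{proof}

\subsection{Killing weights}
For $w\ge1$ and $s\ge0$, let $\M(w,s)$ be the closure of $M^{\otimes w}[s]$ under colimits and extensions of bimodules. Its objects are $(c_w+s)$-connective, and
\[ \M(w,s)\otimes_A\M(w',s')\subset\M(w+w',s+s')\subset\M(w+w',s). \]
A weight graded algebra $B=\bigoplus_{w\ge0}B_w$ has \emph{type $(a,s)$} if
\[ B_0=A,\qquad B_w=0\ \text{ for }0<w<a,\qquad B_w\in\M(w,s)\ \text{ for }w\ge a. \]
Put $\widetilde E(B)=\fib(E(B)\to E(A))$.

To \emph{kill the weight $w\ge a$} is to pass from $B$ to $B/f$, where $f\colon B_w\to B$ is the inclusion and $R=A$. By \eqref{eq:words}, this preserves the type, leaves lower weights unchanged, and makes the weight $w$ part zero. The algebra $C$ of Lemma~\ref{lem:cell} then has type $(w,s)$.

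\begin{lemma}\label{lem:colim}
Let $B^\infty$ be obtained from an algebra of type $(a,s)$ by killing the weights $w,w+1,\dots$ in turn. Then $E(B^\infty)$ is the colimit of the values of $E$ at the finite stages.
\end{lemma}
\begin{proof}
$K$-theory commutes with filtered colimits, so it suffices to treat $\TC$. Let $B$ have type $(a,s)$ and let $v\ge1$. The cyclic bar construction relative to $A$ gives a finite filtration of $\THH(B)_v$ with factors $\THH(A;N)$, where $N\in\M(v,0)$. So $\THH(B)_v$ is $(c_v-2b)$-connective.

If $B$ is a late stage, then $B\to B^\infty$ is an equivalence in low weights. Hence the cone of $\THH(B)\to\THH(B^\infty)$ lies in high weights and is highly connective. In characteristic $p$ we conclude by (F2). In characteristic zero, periodic cyclic homology vanishes in positive weights \cite{Go}. So the $\TT$-fixed points of the cone are its shifted $\TT$-orbits, which are highly connective.
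\end{proof}

\begin{proposition}\label{pp:conv}
The map $\Nil(A;M)\to\TC(A;M)$ is an equivalence.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:cell} with $B=R=A$, $f=0$ and $N$ in a single positive weight gives
\begin{equation}\label{eq:shift}
  \widetilde E(A\<N[1]\>)\simeq\widetilde E(A\ltimes N)[1].
\end{equation}
Taking $N=M[-1]$, we see that it suffices to prove $\widetilde E(A\<M\>)=0$. This algebra has type $(1,0)$. We show that $\widetilde E$ vanishes on all types $(a,s)$, by descending induction on $a+s$.

If $a+s$ is large, then $\M(w,s)$ is $(2b+2)$-connective for all $w\ge a$. Kill the weights $a,a+1,\dots$ of $B$. Each step preserves $E$ by Lemma~\ref{lem:b}(3), and the colimit is $A$. So $\widetilde E(B)=0$ by Lemma~\ref{lem:colim}.

Now assume the claim for the types $(a+1,s)$ and $(a,s+1)$, and let $B$ have type $(a,s)$. Kill the weights $a+1,a+2,\dots$. At each step the algebra $C$ has type $(a+1,s)$, so $E$ does not change. The colimit lies in weights $0$ and $a$, hence is $A\ltimes B_a$. By Lemma~\ref{lem:colim} and \eqref{eq:shift},
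\[ \widetilde E(B)\simeq\widetilde E(A\ltimes B_a)\simeq\widetilde E(A\<B_a[1]\>)[-1]. \]
The last algebra has type $(a,s+1)$, so this vanishes.
\end{proof}

\section{Hochschild homology from Nil \texorpdfstring{$K$}{K}-theory}\label{sec:four}
We now replace an invariant $F$ of pairs by a new invariant $F^\sharp$. In characteristic zero we put $F^\sharp=F$. In the next two subsections the characteristic is $p$.

\subsection{The four-term complex}
Consider the following pairs $(R;L)$, where $R$ is an ordinary additive category.
\begin{itemize}
\item $\q$: finite dimensional vector spaces, with $L=\Hom$.
\item $\q'$: tuples $V=(V_i)_{i\in\ZZ/p}$ of such spaces, with $L(V,W)=\bigoplus_i\Hom(V_i,W_{i+1})$.
\item $\q''$: flags $V_1\subset\dots\subset V_p$ of such spaces, with $L=\Hom$.
\end{itemize}
Together with the zero pair they form a $(2,1)$-category $\mathcal Q$, whose $2$-morphisms are the natural isomorphisms compatible with the bimodule maps. There are morphisms $\mathrm{tot},\gr_1,\dots,\gr_p\colon\q''\to\q$, taking a flag to $V_p$ and to its graded pieces.

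Call a functor $G$ from $\mathcal Q$ to a stable $\infty$-category \emph{additive} if $G(0)=0$ and $(\gr_i)_i\colon G(\q'')\to G(\q)^{\oplus p}$ is an equivalence. The inverse is then given by the flags with a single jump. Evaluating on these flags gives a homotopy, natural in $G$,
\begin{equation}\label{eq:add}
  G(\mathrm{tot})\simeq\sum_iG(\gr_i).
\end{equation}

Let $\ZZ$ act on $\q'$ by the rotation $\rho$, and trivially on $\q$ and $\q''$. There are $\ZZ$-equivariant morphisms
\[ \mathrm{Fr}\colon\q\to\q',\quad V\mapsto(V,\dots,V),\qquad\qquad \mathrm{Ve}\colon\q'\to\q,\quad (V_i)\mapsto\textstyle\bigoplus_iV_i. \]
On bimodules they are the diagonal and the inclusion. The composite $\mathrm{Ve}\circ\mathrm{Fr}$ sends $V$ to $V\otimes\k[c]/(c^p-1)$. It acts on the bimodule by $f\mapsto f\otimes c$, and its equivariant structure is multiplication by $c^{\pm1}$.

Here we use the characteristic. Since $c^p-1=(c-1)^p$, the powers of the ideal $(c-1)$ form a $c$-stable flag, and $c$ acts trivially on its graded pieces. So $\mathrm{Ve}\circ\mathrm{Fr}$ lifts along $\mathrm{tot}$ to an equivariant morphism $\q\to\q''$. The composite of this lift with each $\gr_i$ is the identity, with trivial equivariant structure. By \eqref{eq:add}, $G(\mathrm{Ve}\circ\mathrm{Fr})$ is equivariantly homotopic to $p\cdot\id$.

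Put $X=G(\q)$ and $Y=G(\q')$. The cone of the constant map $X\to X^{h\ZZ}$ is $X[-1]$. Consider
\[ \alpha\colon X\to X^{h\ZZ}\xrightarrow{\mathrm{Fr}}Y^{h\ZZ},\qquad\quad \beta\colon Y^{h\ZZ}\xrightarrow{\mathrm{Ve}}X^{h\ZZ}\to X[-1]. \]
The homotopy just constructed gives a null-homotopy of $\beta\alpha$.

\begin{definition}
For additive $G$, put $G^\sharp=\fib\big(X\xrightarrow{\alpha}\fib\beta\big)[3]$.
\end{definition}

This construction is exact and natural in $G$, and it commutes with exact functors of the target. Since $Y^{h\ZZ}=\fib(1-\rho)$, the object $G^\sharp$ has a finite filtration with factors
\begin{equation}\label{eq:factors}
  X,\qquad Y[1],\qquad Y[2],\qquad X[3].
\end{equation}

Let $F$ be one of $\Nil$, $\TC$, $U$, $U_w$ and $\THH$, and let $(\C;M)$ be a pair. The functor $(R;L)\mapsto F(\C\otimes R;M\otimes L)$ is additive, because tensoring with $\q''$ produces a semiorthogonal decomposition into $p$ copies. Let $F^\sharp(\C;M)$ be the result of applying $\sharp$ to it.

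\subsection{The effect on topological Hochschild homology}

\begin{lemma}\label{lem:pw}
If $p$ divides $w$, then $U_w^\sharp(\C;M)=0$ for every pair $(\C;M)$.
\end{lemma}
\begin{proof}
By (F3) and (F4), it suffices to show that $\sharp$ kills the functor $(R;L)\mapsto\THH(R;L^{\otimes w})$. The result is a perfect $\THH(\k)$-module, so we may reduce modulo $\mu$ and consider $\HH(R;L^{\otimes w})$.

Now $X=\k$, and $Y=\k^p$ has a basis of closed paths of length $w$, one at each vertex. The rotation permutes this basis cyclically, $\mathrm{Fr}$ is the diagonal, and $\mathrm{Ve}$ is the sum. So $Y^{h\ZZ}$ has cohomology $\k$ in degrees $0$ and $1$. The map $\alpha$ is bijective on $H^0$, and $\beta$ is bijective on $H^1$. Hence $X\to\fib\beta$ is an equivalence.
\end{proof}

\begin{lemma}\label{lem:mu}
There is a natural equivalence $\THH^\sharp(\C;M)\simeq\HH(\C;M)$.
\end{lemma}
\begin{proof}
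By (F4), $\THH^\sharp(\C;M)=\THH(\C;M)\otimes_{\THH(\k)}Z$, where $Z=\THH^\sharp(\k;\k)$. The pair $\q'$ has no closed paths of length one, so its $\THH$ vanishes. By \eqref{eq:factors}, $Z$ is the cone of a module map $\gamma\colon\THH(\k)[2]\to\THH(\k)$. Thus $\gamma\in\k\mu$, and we must show that $\gamma\ne0$. For this it suffices to prove that $Z$ has no homotopy in large degrees.

Take the pair $(\k;\k[1])$ and tensor it with $(R;L)\in\mathcal Q$. The square-zero extension is then $R\ltimes L$. The cyclotomic Frobenius, restricted to weight one and projected to weight $p$, is a map $\varphi\colon U_1\to U_p^{tC_p}$ that is natural in $(R;L)$.

For $\q$ and $\q'$, the extension is Morita equivalent to the linearization of a category enriched in finite pointed sets. It is the cyclic quiver with one vertex, respectively $p$ vertices, in which any product of two arrows is zero. Hence $U_w=\THH(\k)\otimes B[w]$, where the finite pointed complex $B[w]$ is the weight $w$ part of the cyclic bar construction. Moreover, $\varphi$ is induced by $\varphi_\k$ and the diagonal homeomorphism $B[1]\cong B[p]^{C_p}$; see \cite{HM,Sp}. The quotient $B[p]/B[p]^{C_p}$ is a finite free pointed $C_p$-complex, so it does not contribute to the Tate construction. Therefore
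\[ \varphi\simeq\varphi_\k\otimes\id_{B[1]}. \]
By (F4), the fibre of $\varphi$ has no homotopy in large degrees, for both $\q$ and $\q'$. By \eqref{eq:factors} the same holds for the fibre of $U_1^\sharp\to(U_p^\sharp)^{tC_p}$. The target is zero by Lemma~\ref{lem:pw}. Finally, $U_1^\sharp\simeq Z\oplus Z[1]$ by (F3), which proves the claim.
\end{proof}

\subsection{The trace}
In either characteristic we now have a natural map
\[ t^\sharp\colon\Nil^\sharp(\C;M)\to\HH(\C;M). \]

\begin{theorem}\label{thm:trace}
\leavevmode
\begin{enumerate}
\item If $A$ is smooth and bounded below and $M$ is positive, then $t^\sharp\colon\Nil^\sharp(A;M)\to\HH(A;M)$ is split surjective.
\item Let $\C$ have a bounded t-structure and let $\Theta$ be a t-exact autoequivalence. Then $\pi_j\Nil^\sharp(\C;\Theta)=0$ for $j\ge2$ in characteristic $p$, and for $j\ge-1$ in characteristic zero.
\end{enumerate}
\end{theorem}
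\begin{proof}
In characteristic $p$, tensoring a pair with $\q'$ replaces it by its $p$-fold product, with the bimodule twisted by a rotation. This preserves the hypotheses of both (1) and (2).

(1) By Proposition~\ref{pp:conv} and \eqref{eq:factors}, we have $\Nil^\sharp(A;M)\simeq\TC^\sharp(A;M)$. We claim that $\TC^\sharp(A;M)\simeq(U^\sharp)^{h\TT}$. In characteristic zero this is (F2). In characteristic $p$, the connectivity of $U_w^\sharp$ tends to infinity by Lemma~\ref{lem:b}(2), so
\[ (U^\sharp)^{tC_p}=\prod_w(U_w^\sharp)^{tC_p}. \]
The factors with $p\mid w$ vanish by Lemma~\ref{lem:pw}. The others vanish by (F3), because $C_p$ acts freely on $\TT/C_w$ when $p\nmid w$. The claim now follows from (F2). Thus $t^\sharp$ is the projection onto the summand of weight one.

(2) For $X,Y$ in the heart, $\RHom(X,\Theta Y)[-1]$ has $H_j=0$ for $j\ge0$. So $\C\to\per(\C\ltimes\Theta[-1])$ is fully faithful on the heart, and (F5) gives $\pi_j\Nil(\C;\Theta)=0$ for $j\ge-1$. In characteristic $p$, apply this to both $\q$ and $\q'$ and use \eqref{eq:factors}.
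\end{proof}

\section{D\'evissage for the diagonal class}\label{sec:lift}
From now on $A$ and $r$ are as in Theorem~\ref{thm:main}. Put $\D=\per A$, and let $\Theta$ be the autoequivalence given by the positive bimodule $M=A^![r]$. We regard $u$ as a class in $\HH_r(\D;M)$.

\subsection{Two categories with t-structures}
Let $\Lambda=\tau_{\ge0}\D$ and $\h=H_0\D$. These have the same objects as $\D$, with truncated morphism complexes. The heart of the standard t-structure on $\Lambda$-modules is the category of $\h$-modules. Since $\h$ is triangulated, the finitely presented $\h$-modules form an abelian subcategory $\operatorname{mod}\h$ closed under extensions. We write $h_P$ for the $\h$-module represented by $P$, and put:
\begin{itemize}
\item $\K=\per\Lambda$, with the extension of scalars $\ell\colon\K\to\D$;
\item $\Ac=\ker\ell$;
\item $\B$, the derived category of complexes of $\h$-modules with bounded homology in $\operatorname{mod}\h$.
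\end{itemize}
Extension of scalars also gives a functor $\K\to\B$. The autoequivalence $\Theta$ acts compatibly on all these categories. It is t-exact on $\Lambda$-modules and on $\B$, because it comes from autoequivalences of $\Lambda$ and $\h$.

The first part of the next lemma is known; see \cite{Ne,Kl,SW}.

\begin{lemma}\label{lem:Ac}
The standard t-structure restricts to a bounded t-structure on $\Ac$, and $\K/\Ac\simeq\D$. Moreover, there is a fibre sequence
\[ \Nil^\sharp(\Ac;\Theta)\to\Nil^\sharp(\K;\Theta)\to\Nil^\sharp(\D;\Theta). \]
\end{lemma}
\begin{proof}
For $X\in\K$, consider the unit $X\to\overline X:=\RHom_\D(-,\ell X)$. If $X$ is the representable module $\nu P=\tau_{\ge0}\RHom(-,P)$, its cone is $\tau_{<0}\RHom(-,P)$. By induction on cones and summands, every $X\in\K$ has three properties:
\begin{itemize}
\item each $H_jX$ lies in $\operatorname{mod}\h$, and $H_jX=0$ for $j\ll0$;
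\item $H_jX\cong H_j\overline X$ for $j\gg0$;
\item the cone of the unit lies in the localizing subcategory generated by $\operatorname{mod}\h$.
\end{itemize}
If $\ell X\ne0$, then $H_j\overline X\ne0$ for every $j$. So $X\in\Ac$ if and only if $X$ has bounded homology.

Every object of $\operatorname{mod}\h$ is the cokernel of $h_P\to h_{P''}$ for some triangle $P'\to P\to P''$. This cokernel is the total cone of $\nu P'\to\nu P\to\nu P''$, so it lies in $\K$. Hence $\Ac$ consists of all $\Lambda$-modules with bounded homology in $\operatorname{mod}\h$, and it inherits the t-structure. By adjunction, $\overline X$ is right orthogonal to $\Ac$. So the unit is the localization away from $\Ac$, which gives $\K/\Ac\simeq\D$.

For the last claim, let $i$ denote induction to $\K\ltimes\Theta[-1]$. For $X'\in\K$ and any $\Lambda$-module $Y$, we have
\[ \RHom(iX',iY)=\RHom(X',Y)\oplus\RHom(X',\Theta Y)[-1]. \]
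So $i\overline X$ is right orthogonal to $i\Ac$. The cone of $iX\to i\overline X$ lies in the localizing subcategory generated by $i\Ac$. Therefore the three square-zero extensions form a localization sequence up to summands. The same holds after tensoring with $\q'$, and we apply $K$-theory.
\end{proof}

\subsection{The lift}
Call a full subcategory $\G\subset\D$ \emph{finite} if it consists of the shifts of finitely many objects, including $0$. Let $\Lambda_\G$ and $\h_\G$ be the corresponding full subcategories of $\Lambda$ and $\h$. Let $\B_\G\subset\B$ be the thick subcategory generated by the cokernels of the maps $h_P\to h_{P''}$, for triangles $P'\to P\to P''$ with all three terms in $\G$. It contains $h_P$ for $P\in\G$, and $\B$ is the filtered union of the $\B_\G$. Coefficients on a subcategory are always obtained by restriction.

\begin{proposition}\label{pp:lift}
There are a finite $\G$ and a class $\tilde u\in\HH_r(\Lambda_\G;\tau_{\ge0}M)$ such that
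\begin{enumerate}
\item the image of $\tilde u$ in $\HH_r(\D;M)$ is $u$;
\item the image of $\tilde u$ in $\HH_r(\B_\G;\Theta)$ is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:trace}(1), $u=t^\sharp z$ for some $z\in\pi_r\Nil^\sharp(\D;\Theta)$. By Theorem~\ref{thm:trace}(2) and our assumption on $r$,
\[ \pi_{r-1}\Nil^\sharp(\Ac;\Theta)=0\qquad\text{and}\qquad\pi_r\Nil^\sharp(\B;\Theta)=0. \]
By Lemma~\ref{lem:Ac} and the first equality, $z$ lifts to $\tilde z\in\pi_r\Nil^\sharp(\K;\Theta)$. Put
\[ \tilde u=t^\sharp\tilde z\in\HH_r(\K;\Theta)=\HH_r(\Lambda;\tau_{\ge0}M). \]
It maps to $u$. By the second equality it maps to zero in $\HH_r(\B;\Theta)$. Hochschild homology commutes with filtered unions, so the class and both relations are defined over some finite $\G$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
Fix $\G$ and $\tilde u$ as in Proposition~\ref{pp:lift}. Let $G$ be the sum of finitely many objects whose shifts make up $\G$.

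\subsection{The diagonal}
\begin{proposition}\label{pp:D}
$\Delta\in\<G^\vee\boxtimes G\>_{r+1}$.
\end{proposition}
\begin{proof}
The morphism complexes of $\Lambda_\G$ and the bimodule $\tau_{\ge0}M$ lie in homological degrees $\ge0$. So a Hochschild cycle of degree $r$ representing $\tilde u$ has length at most $r$.

Let $\BC_{\le r}\to\Delta$ be the part of length at most $r$ of the bar complex formed from objects of $\G$. By Proposition~\ref{pp:lift}(1), $u$ lifts to
\[ H_0(A^!\otimes_{A^e}\BC_{\le r})=\Hom_{A^e}(\Delta,\BC_{\le r}). \]
Since $u$ corresponds to $\id_\Delta$, the diagonal is a summand of $\BC_{\le r}$. The latter is an $(r+1)$-step extension of sums of shifts of summands of $G^\vee\boxtimes G$. Now apply \eqref{eq:BV}.
\end{proof}

\subsection{Ghosts}
A map $Y\to Y'$ of $\D$-modules is a \emph{ghost} if $H_*Y(P)\to H_*Y'(P)$ is zero for all $P\in\G$.

\begin{proposition}\label{pp:ghost}
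If $Y_0\in\D$, then every composite $g\colon Y_0\to Y_1\to\dots\to Y_r$ of $r$ ghosts is zero.
\end{proposition}
\begin{proof}
Put $Z=\RHom(Y_0,-)$ and define bimodules $N_i(P,Q)=Y_i(P)\otimes Z(Q)$. Then
\[ \HH_0(\D;N_i)=H_0(Y_i\otimes_\D Z)=\Hom(Y_0,Y_i). \]
By \eqref{eq:u} there is $\theta\colon M\to N_0[r]$ with $\theta_*u=\id_{Y_0}$. So $g$ is the image of $u$ under $M\to N_0[r]\to N_r[r]$.

\emph{Step 1.} Restrict all bimodules to $\Lambda_\G$. There each map $N_i\to N_{i+1}$ is zero on homology. Since it vanishes on $H_j$, the map $\tau_{\ge j}N_i\to\tau_{\ge j}N_{i+1}$ lifts to $\tau_{\ge j+1}N_{i+1}$. Since it also vanishes on $H_{j+1}$, the resulting map $\tau_{\ge j}N_i\to H_{j+1}N_{i+1}[j+1]$ factors through $H_jN_i[j]$. We obtain a commutative diagram
\[\xymatrix@C=1.2pc{
 \tau_{\ge0}M\ar[r]\ar[d]&(\tau_{\ge-r}N_0)[r]\ar[r]\ar[d]&(\tau_{\ge1-r}N_1)[r]\ar[r]\ar[d]&\cdots\ar[r]&(\tau_{\ge0}N_r)[r]\ar[d]\\
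 H_0M\ar[r]&H_{-r}N_0\ar[r]&(H_{1-r}N_1)[1]\ar[r]&\cdots\ar[r]&(H_0N_r)[r].
}\]
Each arrow in the lower row is a morphism or an $\Ext^1$-class between objects of the heart. It therefore comes from the derived category of $\h_\G$-bimodules. Let $\xi\colon H_0M\to(H_0N_r)[r]$ be the composite in that category.

The upper row sends $\tilde u$ to a class in $\HH_0(\Lambda_\G;\tau_{\ge0}N_r)$ whose image in $\HH_0(\D;N_r)$ is $g$. By connectivity,
\[ \HH_0(\Lambda_\G;\tau_{\ge0}N_r)\cong\HH_0(\h_\G;H_0N_r). \]
Under this isomorphism the class becomes $\xi_*\bar u$, where $\bar u$ is the image of $\tilde u$ in $\HH_r(\h_\G;H_0M)$. It remains to prove $\xi_*\bar u=0$.

\emph{Step 2.} A generator of $\B_\G$ has a resolution by the modules represented by the rotated triangle,
\begin{equation}\label{eq:res}
  \cdots\to h_{P[-1]}\to h_{P''[-1]}\to h_{P'}\to h_P\to h_{P''}.
\end{equation}
So the objects of $\B_\G$ are induced from $\h_\G$, and we identify them with their restrictions to $\h_\G$. Any complex $N$ of $\h_\G$-bimodules extends functorially to a $\B_\G$-bimodule
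\[ \widehat N(X,X')=\RHom_{\h_\G}(X,X'\otimes_{\h_\G}N). \]
This gives a natural map $\iota_N\colon\HH(\h_\G;N)\to\HH(\B_\G;\widehat N)$. For $N=H_0M$, the extension is $\RHom_\B(X,\Theta X')$. By Proposition~\ref{pp:lift}(2), we have $\iota_{H_0M}(\bar u)=0$. By naturality, $\iota_{H_0N_r}(\xi_*\bar u)=0$.

\emph{Step 3.} We show that $\iota_N$ is split injective for $N=H_0N_r$. By the K\"unneth formula,
\[ N=\bigoplus_jY^j\otimes Z^j,\qquad\text{where}\quad Y^j=H_jY_r,\quad Z^j=H_{-j}Z. \]
Each $Z^j$ is a homological functor, so it takes \eqref{eq:res} to a complex that is exact except at its right end. Hence, for fixed $X'\in\B_\G$, the complexes $X'\otimes_{\h_\G}Z^j$ are bounded uniformly in $j$. By \eqref{eq:res} again, $\RHom(X,-)$ commutes with uniformly bounded direct sums for $X\in\B_\G$. Therefore
\[ \widehat N(X,X')\simeq\bigoplus_j\RHom(X,Y^j)\otimes(X'\otimes_{\h_\G}Z^j). \]
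The evaluation maps $\RHom(X,Y^j)\otimes X\to Y^j$ now induce
\[ \HH(\B_\G;\widehat N)\to\bigoplus_jY^j\otimes_{\h_\G}Z^j=\HH(\h_\G;N), \]
which is left inverse to $\iota_N$. Thus $\xi_*\bar u=0$, and so $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{pp:D} gives $\Ddim\D\le r$. Let $Y_0\in\D$, and define inductively
\[ Y_{i+1}=\Cone\Big(\bigoplus_{P\in\G,\ P\to Y_i}P\to Y_i\Big). \]
Each $Y_i\to Y_{i+1}$ is a ghost, so $Y_0\to Y_r$ is zero by Proposition~\ref{pp:ghost}. Hence $Y_0$ is a summand of the fibre of this map, which is an $r$-step extension of sums of objects of $\G$. By \eqref{eq:BV}, $Y_0\in\<G\>_r$. Thus $\Rdim\D\le r-1$.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{Smooth varieties}
\begin{proof}[Proof of Theorems~\ref{thm:Orlov} and \ref{thm:diag}]
First let $\k$ satisfy \eqref{eq:field}. Choose a generator $G$ of $\D^b(\coh X)$ and put $A=\RHom(G,G)$. Then $A$-bimodules correspond to complexes on $X\times X$ \cite{BV,To}. The diagonal corresponds to the perfect complex $\mathcal O_\Delta$, and $A^!$ corresponds to its dual $\Delta_*\omega_X^{-1}[-n]$. So $A$ is smooth, $A^!$ is invertible, and
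\[ (A^!)^{\otimes_Aw}=\RHom(G,G\otimes\omega_X^{-w})[-wn]. \]
The complexes $\RHom(G,G\otimes\omega_X^{-w})$ are bounded uniformly in $w\ge0$. Hence $A$ is admissible and $\Sdim A\le n$.

If $n\ge2$, Theorem~\ref{thm:main} with $r=n+1$ gives $\Rdim X\le n$ and $\Ddim X\le n+1$. If $n\le1$, then $\Ddim X\le2n\le n+1$ by \cite{Ro}. This proves Theorem~\ref{thm:diag}. Over an algebraically closed field, the bound $\Rdim X\le n$ is trivial for $n=0$. For $n=1$ it follows from \cite{Or} by restricting from a smooth compactification.

Now let $\k$ be any field of characteristic $p$. By the above, some object $G$ generates $\D^b(\coh X_{\bar\k})$ in $n+1$ steps. It descends to an object $G_1$ over a finite extension $\k_1$. For $Y\in\D^b(\coh X)$, the triangles and the retraction exhibiting $Y_{\bar\k}\in\<G\>_{n+1}$ are defined over a finite extension $\k_2\supset\k_1$. Push them forward to $X$. This shows that $Y^{\oplus[\k_2:\k]}$, and hence $Y$, is generated in $n+1$ steps by the pushforward of $G_1$. So $\Rdim X\le n$. The opposite inequality is \cite[Prop.~7.17]{Ro}.
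\end{proof}

\subsection{Global dimension and Serre dimension}
\begin{corollary}\label{cor:gldim}
Let $\D$ be a smooth and proper category over a perfect field of characteristic $p$, with $\gldim\D<\infty$. Then
\[ \Rdim\D\le\max\{2,\lfloor\gldim\D\rfloor\}\qquad\text{and}\qquad\Ddim\D\le\max\{3,\lfloor\gldim\D\rfloor+1\}. \]
Over a field algebraic over $\QQ$ we have $\Ddim\D\le\lfloor\gldim\D\rfloor+1$.
\end{corollary}
\begin{proof}
We only need $\Sdim\D\le\gldim\sigma$ for every $\sigma$, which is \cite[Thm.~4.2]{KOT}. The argument works over any field. If $B$ is the top Harder--Narasimhan factor of $\Se Y$, then $\Hom(Y,B)\ne0$ by Serre duality. So $\phi^+(\Se Y)\le\phi^+(Y)+\gldim\sigma$. Hence $\Hom(A,\Se^wA[-i])\ne0$ implies $i\le w\gldim\sigma+\phi^+(A)-\phi^-(A)$.
\end{proof}

\begin{example}
If $\Se^a\cong[b]$ with $a>0$, then $\Sdim\D=b/a$. By \cite{Q}, this is also the value of $\gldim$ at any solution of the Gepner equation $\Se(\sigma)=(b/a)\cdot\sigma$. Theorem~\ref{thm:main} applies whether or not such a solution is known. For a Dynkin quiver over $\overline\QQ$, the value $1-2/h$ gives the classical facts $\Rdim=0$ and $\Ddim\le1$. For a smooth and proper Calabi--Yau-$N$ category over $\overline{\mathbb F}_p$ with $N\ge2$, we get $\Rdim\le N$ and $\Ddim\le N+1$.
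\end{example}

\begin{corollary}
Every nonzero smooth and proper dg algebra over a field of characteristic $p$ has non-negative upper Serre dimension.
\end{corollary}
\begin{proof}
We may assume that the field is perfect. Suppose $\Sdim A<0$, and let $\D'=\per A\otimes\D^b(\coh\mathbb P^3)$. Serre dimension is additive \cite{EL}, so $\Sdim\D'<3$. Theorem~\ref{thm:main} gives $\Rdim\D'\le2$.

On the other hand, the forgetful functor $\D'\to\D^b(\coh\mathbb P^3)$ sends $A\boxtimes Y$ to $H^*(A)\otimes Y$. So every object of the target is a summand of an object in the image. Hence $\Rdim\D'\ge3$, a contradiction.
\end{proof}

\subsection{Dependence on the ground field}
\begin{proposition}\label{pp:trans}
Let $C$ be an elliptic curve over a field $\k$ of characteristic zero, with $j(C)$ transcendental over $\QQ$. Then $\Ddim C^n=2n$.
\end{proposition}
\begin{proof}
The upper bound is Rouquier's. Choose a derivation $\partial$ of $\k$ with $\partial j(C)\ne0$. Base change along $\k\to\k[\epsilon]$, $a\mapsto a+\epsilon\partial a$, is a first order deformation of $X=C^n$. Its class $\kappa\in H^1(X,T_X)\subset\HH^2(X)$ is a sum of nonzero classes, one from each factor. So $\kappa^n\ne0$ by the K\"unneth formula.

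Suppose that $\Delta\in\<G^\vee\boxtimes G\>_{l+1}$. We may assume that $G$ is a generator. Choose a minimal $A_\infty$-model $(m_i)_{i\ge2}$ of $\RHom(G,G)$, and a basis of it. The same base change replaces the structure constants $m_i$ by $m_i+\epsilon\partial m_i$. Under the identification of $\HH^2$ with first order deformations (see \cite{LV}), $\kappa$ is therefore represented, up to sign, by the cochain $(\partial m_i)_{i\ge2}$. So $\kappa^n$ is represented by a cochain that vanishes on the part $\BC_{\le2n-1}$ of the bar resolution.

The map $\Delta\to\Cone(\BC_{\le l}\to\Delta)$ is a composite of $l+1$ maps that vanish on cohomology. It is zero by the ghost lemma \cite{Ro}, so $\BC_{\le l}\to\Delta$ splits. Since $\kappa^n\ne0$, we get $l\ge2n$.
\end{proof}

Apply this to the $n$-th power of the Legendre family over $\QQ$. The diagonal dimension is $2n$ at the generic point, and at most $n+1$ at every closed point by Theorem~\ref{thm:diag}. So for $n\ge2$ it is not upper semicontinuous, contrary to the expectation stated in the introduction of \cite{EL}.

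\section{Further studies}\label{sec:further}
The condition $r\ge3$ is used only in Proposition~\ref{pp:lift}. For varieties it causes no loss, because curves were already understood.

\begin{question}
Does $\Rdim\D\le\Sdim\D$ hold in characteristic $p$ when $\Sdim\D<2$?
\end{question}

Our generator comes from a finiteness argument in $K$-theory and is not explicit. For a Dynkin quiver, the stable objects at the Gepner point are all the indecomposables \cite{Q}, so they give an optimal generator.

\begin{question}
Suppose that $\gldim\sigma<r$. Can the object $G$ of Section~\ref{sec:main} be chosen to be a sum of $\sigma$-semistable objects?
\end{question}

\end{document}
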